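\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsthm, amsmath, amssymb}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ad}{\mathbb A_{\mathbb Q}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\PGL}{PGL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\begin{document}

\title[Manin--Peyre fails for weak Fano varieties]{The classical Manin--Peyre conjecture is false for weak Fano varieties}
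\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} The Manin--Peyre conjecture describes the rational points of bounded anticanonical height outside a thin set. We show that, with its classical leading constant, it is false for smooth weak Fano varieties over $\Q$. We construct two such varieties with the property that, if the conjecture holds for the first, then some adelic region of the second contains almost twice the predicted number of points, whichever thin set is removed. The factor two is the Tamagawa number of $\PGL_2$. \end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a weak Fano variety over $\Q$, by which we mean a smooth projective geometrically integral variety with $-K_X$ nef and big, and let $r$ be the rank of $\Pic X$. An adelic metric on $-K_X$ determines a height $H$ on $X(\Q)$ and a measure $\tau_{X,v}$ on $X(\Q_v)$ for each place $v$. Weak Fano varieties are the crepant resolutions of Gorenstein canonical Fano varieties, such as the singular del Pezzo surfaces on which Manin's conjecture has often been tested.

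A subset of $X(\Q)$ is \emph{thin} if it is covered by the images of the rational points under finitely many morphisms to $X$, each generically finite onto its image and without a rational section. Examples beginning with \cite{BT96} show that a thin set must be discarded before counting.

The predicted constant has three ingredients. These are
\[ \alpha(X)=\frac{1}{(r-1)!}\int_{\Eff(X)^\vee} e^{\langle K_X,\xi\rangle}\,d\xi, \qquad \beta(X)=|H^1(\Q,\Pic X_{\Qbar})|, \]
where $d\xi$ gives covolume one to the lattice dual to $\Pic X$, and the Tamagawa measure
\[ \tau_X=\Bigl(\lim_{s\to1}(s-1)^rL(s,\Pic X_{\Qbar})\Bigr)\,\tau_{X,\infty}\prod_p L_p(1,\Pic X_{\Qbar})^{-1}\tau_{X,p}. \]
We write $\tau_X^{\Br}$ for the restriction of $\tau_X$ to the Brauer--Manin set $X(\Ad)^{\Br}$. The following statement grew out of work of Franke, Manin and Tschinkel \cite{FMT}, Peyre \cite{Pe95, Pe03}, Batyrev and Tschinkel \cite{BT98}, and Salberger \cite{Sal}.

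\begin{conjecture}[Manin--Peyre, with the classical constant]\label{manin} Let $X$ be a weak Fano variety over $\Q$ such that $X(\Q)$ is not thin. Then there is a thin set $\Theta\subset X(\Q)$ such that, for every adelic metric,
\[ \frac{1}{B(\log B)^{r-1}}\sum_{\substack{x\in X(\Q)\setminus\Theta\\ H(x)\le B}}\delta_x\longrightarrow\alpha(X)\beta(X)\tau_X^{\Br} \]
weakly on $X(\Ad)$ as $B\to\infty$. \end{conjecture}

This amounts to the usual asymptotic formula for the number of points, with one thin set serving for all metrics; see \cite[\S3]{Pe95}.

Lehmann, Sengupta and Tanimoto \cite{LST} proved that, for a nef and big line bundle, the subvarieties and covers with larger predicted growth account for only a thin set. So the method of \cite{BT96} cannot refute Conjecture \ref{manin}. Lehmann and Tanimoto \cite{LT} recently found a counterexample in which $-K_X$ is big but not nef. In another direction, Loughran and Santens \cite{LS24} proposed that $\beta(X)$ should be replaced by $|\Br X/\Br\Q|$, so as to include transcendental classes. According to \cite[\S2]{LS26}, forthcoming work of Chan, Koymans, Pagano, Rome and Santens gives a singular almost Fano variety with more points than the classical constant allows.

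We show that the classical constant is already wrong for smooth varieties with nef and big anticanonical class.

\begin{theorem}\label{main} Conjecture \ref{manin} is false. More precisely, for each $\epsilon>0$ there are weak Fano varieties $W$ and $X$ over $\Q$, with $W$ of dimension $11$ and independent of $\epsilon$, that have the following properties.
\begin{enumerate}
\item Neither $W(\Q)$ nor $X(\Q)$ is thin.
\item Suppose Conjecture \ref{manin} holds for $W$. Then for every adelic metric on $-K_X$ and every thin set $\Theta\subset X(\Q)$ there is a nonempty open set $U\subset X(\Ad)$, disjoint from $\Theta$ and with boundary of measure zero, such that
\[ \liminf_{B\to\infty}\frac{\#\{x\in X(\Q)\cap U\mid H(x)\le B\}}{B(\log B)^{r-1}}\ge(2-\epsilon)\,\alpha(X)\beta(X)\tau_X(U). \]
\end{enumerate}
\end{theorem}

Conjecture \ref{manin} for $X$ would bound the left side by $\alpha(X)\beta(X)\tau_X(U)$, which is positive. Thus for $\epsilon<1$ the conjecture fails for at least one of $W$ and $X$.

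The proof compares the two varieties without counting points on either. The group $G=\PGL_2$ acts on $W$, and $X$ is a free GIT quotient of $Y=W\times F$, where $F$ is a large Grassmannian. We arrange that $X$ and $Y$ have the same Picard group and nearly the same $\alpha$. The rational points of $Y$ in an adelic fundamental domain for $G(\Q)$ map injectively to $X(\Q)$. But this domain has twice the measure of its image, because $G$ has Tamagawa number $2$. Comparisons of Tamagawa measures along torsors go back, for tori, to Salberger \cite{Sal}.

The main difficulty is to find $W$. For the quotient to be smooth there should be no strictly semistable points, and for the Picard groups to agree every line bundle must be linearizable for $\PGL_2$, not just for $\operatorname{SL}_2$. Together these conditions force the $G$-bundle over $X_{\CC}$ to have a nonzero Brauer class. Fano varieties with such a class were first constructed by Ottem and Rennemo \cite{OR}, and a weak Fano example appears in \cite{LZZ}. From \cite{OR} we take the idea of cutting away the strictly semistable points by invariant equations and controlling the topology by the Lefschetz theorem of Goresky and MacPherson. We need in addition that the variety \emph{before} taking the quotient is smooth and weak Fano, although invariant equations are singular along the unstable locus. We choose the equations so that these singularities have crepant resolutions.

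\begin{remark} The argument does not decide which of $W$ and $X$ is the counterexample. We expect it to be $X$, in accordance with the constant of \cite{LS24}, which Theorem \ref{main} does not contradict. The only property of $\beta$ that we use is that it depends only on the Galois module $\Pic X_{\Qbar}$ up to trivial summands, so no other positive factor of this kind can repair the conjecture. Our construction does not make $-K$ ample, and we do not settle the case of Fano varieties. \end{remark}

\section{Proofs}

Let $G=\PGL_2$, let $T$ be its diagonal torus, and let $\lambda(t)=\operatorname{diag}(t,1)$. Varieties and actions are defined over $\Q$, but in geometric arguments points are complex points. Since $G$ is connected and has no nontrivial characters, a line bundle on a $G$-variety has at most one linearization. In particular, linearizations descend to $\Q$.

\begin{defi} A $G$-variety is \emph{semifree} if every point fixed by a nontrivial element of $T$ is fixed by $T$.

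Let $L$ be a linearized line bundle on a projective $G$-variety $P$. For $x\in P$ and a line $\ell\subset\CC^2$, choose $\gamma\in G$ taking the first coordinate axis to $\ell$. Let $\mu_\ell(x,L)$ be the weight of $\gamma\lambda\gamma^{-1}$ on the fiber of $L^{-1}$ at $\lim_{t\to0}\gamma\lambda(t)\gamma^{-1}x$. \end{defi}

The integer $\mu_\ell(x,L)$ is independent of $\gamma$, additive in $L$, compatible with pullback, and bounded for fixed $L$. For $\mathcal O(1)$ on the projectivization of a representation, it is the least weight occurring in $x$. If $L$ is ample, the Hilbert--Mumford criterion \cite[Chapter 2]{MFK} says that $x$ is stable (respectively, semistable) if and only if $\mu_\ell(x,L)<0$ (respectively, $\le0$) for all $\ell$.

\begin{lemma}\label{quotient} Let $P$ be a projective semifree $G$-variety and $L$ an ample linearized line bundle for which $\mu_\ell(x,L)$ is never zero. If the stable locus $P^s$ is smooth, then it is a principal $G$-bundle over a smooth projective variety, whose canonical bundle pulls back to $K_{P^s}$. \end{lemma}

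\begin{proof} Every semistable point is stable, so $P^s/G$ is projective. A stable point has finite stabilizer. A nontrivial element of this stabilizer would be conjugate into $T$, and then the stabilizer would contain a torus. So the action is free, and Luna's slice theorem shows that the quotient map is a principal bundle. An invariant volume form on $G$ trivializes the relative canonical bundle. \end{proof}

We now construct $W$. Let $V=\mathfrak{sl}_2^3\oplus\Q^3$, with $G$ acting trivially on the last summand. We write a vector $z=(u_1,u_2,u_3,y)$ also as $(a,b,c,y)$, where $a,b,c\in\CC^3$ and
\[ u_j=\begin{pmatrix}b_j&a_j\\ c_j&-b_j\end{pmatrix}. \]
The weights of $\lambda$ on $a,b,c,y$ are $1,0,-1,0$. For $z\in\PP(V)$ put $\mu_\ell(z)=\mu_\ell(z,\mathcal O(1))\in\{-1,0,1\}$. Then $\mu_\ell(z)\ge0$ if and only if every $u_j$ preserves $\ell$, and $\mu_\ell(z)=1$ if and only if $y=0$ and every $u_j$ kills $\ell$. In the latter case we call $z$ \emph{null} along $\ell$. The null points form a copy of $\PP^1\times\PP^2$.

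For a $2\times2$ matrix $g$, set
\[ g\cdot z=\bigl(gu_1\adj(g),\ gu_2\adj(g),\ gu_3\adj(g),\ \det(g)\,y\bigr). \]
For invertible $g$ this gives the action on $\PP(V)$. If $g$ has rank one and kernel $\ell$, then $\adj(g)$ has image $\ell$. Hence $g\cdot z=0$ if $\mu_\ell(z)\ge0$, and $g\cdot z$ is a nonzero null vector if $\mu_\ell(z)=-1$.

The following lemma supplies both of the crepant resolutions that we need.

\begin{lemma}\label{resolution} Let $n\in\{1,2\}$. Let $P$ be an irreducible projective semifree $G$-variety with an ample linearized line bundle $A$, and let $\rho=(\rho_i):P\to\PP(V)^n$ be an equivariant morphism. Put $\sigma=\rho^*\mathcal O(1,\dots,1)$, and let $\Sigma\subset P$ be the closed set where all the $\rho_i(x)$ are null along a common line. Suppose that $P\setminus\Sigma$ is nonempty and smooth, with anticanonical class $(2/n)\sigma$.

Then $P\setminus\Sigma$ is a dense invariant open subset of a smooth projective semifree $G$-variety $P'$, the map $\rho$ extends to $\rho':P'\to\PP(V)^n$, and $-K_{P'}=(2/n)\rho'^*\mathcal O(1,\dots,1)$. Each $\rho_i'$ sends the added points to null points. \end{lemma}

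\begin{proof} Let $\gamma\in G$ act on the space $\PP^3$ of $2\times2$ matrices by $g\mapsto g\gamma^{-1}$. This action is semifree, and $\mu_\ell(g,\mathcal O(2))$ is $1$ if $g(\ell)=0$ and $-1$ otherwise. Polarize $P\times\PP^3$ by
\[ A+k\bigl(2\sigma+(2n-1)\mathcal O(2)\bigr) \]
with $k$ large. The value of $\mu_\ell$ at $(x,g)$ then has the sign of the odd number $2\mu_\ell(x,\sigma)\pm(2n-1)$, where the sign is $+$ exactly when $g(\ell)=0$. So it is never zero. It is negative for all $\ell$ if and only if $\mu_\ell(x,\sigma)<n$ for all $\ell$ and $\mu_\ell(x,\sigma)=-n$ whenever $g(\ell)=0$. Thus the stable locus is
\[ \{(x,g)\mid x\notin\Sigma,\ \ g\cdot\rho_i(x)\ne0\text{ for all }i\}, \]
which is smooth. Let $P'$ be the quotient given by Lemma \ref{quotient}, with $G$ acting by left multiplication on $g$.

The map $x\mapsto(x,1)$ identifies $P\setminus\Sigma$ equivariantly with the locus $\det g\ne0$ in $P'$, and $\rho_i'(x,g)=g\cdot\rho_i(x)$ extends $\rho_i$. This formula is quadratic in $g$. So $(2/n)\rho'^*\mathcal O(1,\dots,1)$ pulls back to $(2/n)\sigma+\mathcal O(4)$, the anticanonical class of the stable locus, and therefore equals $-K_{P'}$.

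It remains to check semifreeness at points where $g$ has rank one. The image of $g$ depends only on the point of $P'$. If a nontrivial element of $T$ fixes the point, then this image is a coordinate axis, and left multiplication by $T$ only rescales $g$. \end{proof}

The invariant quadratic forms on $V$ are spanned by the $\tr(u_iu_j)$ and the $y_iy_j$. In other words, they are the forms
\[ q(b,b)+q(a,c)+q'(y,y) \]
with $q,q'$ symmetric bilinear forms. Their common zeros are the null points, since an isotropic subspace of $\mathfrak{sl}_2$ has dimension at most one.

\begin{defi} Let $Z\subset\PP(V)=\PP^{11}$ be the intersection of five general invariant quadrics, chosen so that $Z_0=Z\cap\{a=c=0\}$ has a rational point. Let $M\subset Z\times Z$ be the zero locus of
\[ \Phi(z,z')=\sum_{i,j}m_{ij}\tr(u_iu_j')+\sum_{i,j}m'_{ij}y_iy_j', \]
where $m$ and $m'$ are general bilinear forms on $\Q^3$. \end{defi}

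The condition on $Z_0$ is compatible with any Zariski open condition on the quadrics. Indeed, the pairs consisting of five invariant forms and a point of $Z_0$ make up a vector bundle over $\PP^5$, which dominates the space of five forms.

Let $Z^\circ$ be the set of non-null points of $Z$. By Bertini's theorem $Z^\circ$ is smooth of dimension $6$. So $Z$ is a normal, irreducible complete intersection with $-K_Z=\mathcal O(2)$. By generality it has the following properties.
\begin{enumerate}
\item[(a)] No point of $Z$ has $u_1=u_2=u_3=0$, as five general conics have no common point.
\item[(b)] At a point of $Z^\circ$ with $y=0$, the $u_j$ span $\mathfrak{sl}_2$. This is because their Gram matrix is nonzero and satisfies five general linear conditions, and so is invertible.
\item[(c)] The set $Z_0$ is finite. It lies in $Z^\circ$, and $y\neq0$ on it by (b). Hence $M$ is disjoint from $Z_0\times Z_0$.
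\end{enumerate}
Moreover $Z$ is semifree. A point fixed by a nontrivial element of $T$ but not by $T$ would have $b=y=0$ and $a,c\ne0$. It would be null by (b), whereas a null point with $b=0$ has $a=0$ or $c=0$.

Lemma \ref{resolution} with $n=1$ now gives a smooth semifree $Z'$ and a morphism $Z'\to Z$ that is an isomorphism over $Z^\circ$, with $-K_{Z'}$ the pullback of $\mathcal O(2)$. Let $\widetilde M\subset Z'\times Z'$ be the scheme-theoretic preimage of $M$. Let $\Sigma\subset\widetilde M$ be the set where both images in $Z$ are null along the same line.

\begin{lemma}\label{smooth} The scheme $\widetilde M$ is normal, irreducible, and smooth away from $\Sigma$. \end{lemma}

\begin{proof} By Bertini's theorem we need only check smoothness above a common zero $(z,z')$ of the forms $\tr(u_iu_j')$ and $y_iy_j'$. By symmetry assume $y=0$. If $z$ were not null, then (b) would force every $u_j'$ to vanish, contrary to (a). So, after applying an element of $G$, we have
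\begin{equation}\label{base} z=(a,0,0,0),\qquad z'=(a',b',0,y'). \end{equation}
If $z'$ is null, then $b'=y'=0$ and we are in $\Sigma$. Otherwise $z'\in Z^\circ$, and it is enough to show that the linear form $\Phi(z,\cdot)=m(a,c')$ has nonzero differential on $Z^\circ$ at $z'$.

The set of points of $Z^\circ$ where this form and its differential vanish is closed and $T$-invariant. If it contained $z'$, it would contain
\[ \lim_{t\to0}\lambda(t)z'=(0,b',0,y')\in Z_0. \]
At this point the five quadrics have vanishing derivatives in all the $c'$-directions, so these directions are tangent to $Z$. As $m$ is invertible and $a\ne0$, the form $m(a,c')$ is nonzero on one of them. This is a contradiction.

Finally, $Z'\setminus Z^\circ$ has dimension $5$ and maps equivariantly to $\PP^1$, and $\Sigma$ is its fiber square. Thus $\Sigma$ has dimension $9$, and the $11$-dimensional hypersurface $\widetilde M$ is normal. It is connected because it is a nef and big divisor. \end{proof}

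By adjunction, the anticanonical bundle of $\widetilde M\setminus\Sigma$ is the pullback of $\mathcal O(1,1)$. We define $W$ by applying Lemma \ref{resolution} to $\widetilde M$, with $n=2$.

\begin{lemma}\label{W} The variety $W$ is a semifree weak Fano variety of dimension $11$. Furthermore:
\begin{enumerate}
\item Every line bundle on $W_{\CC}$ is $G$-linearizable.
\item There is an ample line bundle $A$ on $W$ such that no $T$-fixed point has weight zero on both $K_W$ and $A$.
\end{enumerate}
\end{lemma}

\begin{proof} We have a birational morphism $W\to M$. Let $\sigma_1,\sigma_2$ be the pullbacks of the two hyperplane classes. Then $-K_W=\sigma_1+\sigma_2$ is nef and big.

For (1) we use the following case of the Lefschetz theorem of Goresky and MacPherson \cite[p.~150]{GM}. Let $P$ be a smooth connected complex variety with a morphism to projective space whose nonempty fibers have dimension $3$. Let $P_1$ be the preimage of a general linear subspace of codimension $e$. Then $\pi_i(P_1)\to\pi_i(P)$ is bijective for $i<\dim P-e-3$ and surjective for $i=\dim P-e-3$.

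First take for $P$ the stable locus of $\PP(V)$, mapped by the invariant quadrics. These have no semistable common zero, so they define a finite map on the GIT quotient, and the fibers in $P$ are finite unions of three-dimensional orbits. The complement of $P$ is $G\cdot\{c=0\}$, which has codimension $2$. Taking $e=5$, we find that $Z^s=Z\cap P$ is simply connected and that $H^2(Z^s,\Z)$ is generated by the hyperplane class.

Next take $P=Z^s\times Z^s$, mapped by the forms $\tr(u_iu_j')$ and $y_iy_j'$. By \eqref{base} their common zeros on $Z\times Z$ are unstable for $\mathcal O(1,1)$, while the points of $P$ are stable. So again the fibers have dimension $3$. Taking $e=1$, we find that $\sigma_1$ and $\sigma_2$ generate $H^2(M^\circ,\Z)$, where $M^\circ=M\cap(Z^s\times Z^s)$.

Now $M^\circ$ is an invariant open subset of $W$. Hence $H^2(W_{\CC},\Z)$ is generated by $\sigma_1$, $\sigma_2$, and the prime divisors in $W\setminus M^\circ$. These divisors are invariant because $G$ is connected, so all the generators come from linearizable line bundles. Since $H^1(W,\mathcal O)=0$, the group $\Pic W_{\CC}$ injects into $H^2(W_{\CC},\Z)$, and (1) follows.

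A $T$-fixed point with weight zero on both $K_W$ and $\sigma_1$ would map to $Z_0\times Z_0$, which (c) excludes. So in (2) we may take any ample class plus a large multiple of $\sigma_1$. \end{proof}

We will see in Lemma \ref{nonthin}, which is independent of what comes in between, that $W(\Q)$ is not thin. In particular it is nonempty.

For $N\ge4$, let $F$ be the Grassmannian of two-dimensional subspaces of $\Q^2\otimes\Q^N$, and let $h$ be the Pl\"ucker class, so that $-K_F=2Nh$. The group $G$ acts semifreely on $F$, the class $h$ is linearized, and
\[ \mu_\ell(f,h)=\dim\bigl(f\cap(\ell\otimes\CC^N)\bigr)-1. \]
So the stable locus $F^s$ consists of the planes containing no nonzero decomposable tensor, and its complement has codimension $N-2\ge2$. Put $Y=W\times F$. From now on $r$ is the rank of $\Pic Y=\Pic W\oplus\Z h$.

\begin{lemma}\label{X} There is a constant $C$ such that, for all large $N$, there are an invariant open set $Y^s\subset Y$ containing $W\times F^s$, a weak Fano variety $X$, and a principal $G$-bundle $\pi:Y^s\to X$, with the following properties.
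\begin{enumerate}
\item Pullback gives an isomorphism of Galois modules $\Pic X_{\Qbar}\cong\Pic Y_{\Qbar}$. In particular $\beta(X)=\beta(W)$.
\item We have $\alpha(Y)\ge(1-C/N)\alpha(X)$.
\end{enumerate}
\end{lemma}

\begin{proof} Take $2N$ larger than all the $|\mu_\ell(w,K_W)|$. Then
\[ \mu_\ell((w,f),-K_Y)=\mu_\ell(w,-K_W)+2N\mu_\ell(f,h) \]
is negative if $f\in F^s$, and it vanishes only if both terms do. In that case $\mu_\ell(w,A)\ne0$ by Lemma \ref{W}(2). So for all large $k$, the ample class $A-kK_Y$ satisfies the hypothesis of Lemma \ref{quotient}, with a stable locus $Y^s$ that contains $W\times F^s$ and does not depend on $k$. Let $X$ be the quotient. As $A-kK_Y$ descends to an ample class for all large $k$, the class $-K_X$ is nef.

Line bundles on $X_{\Qbar}$ correspond to linearized line bundles on $Y^s_{\Qbar}$. The complement of $Y^s$ has codimension at least $2$, and by Lemma \ref{W}(1) every line bundle on $Y_{\Qbar}$ has a unique linearization. This gives (1). Since $Y$ and $X$ have rational points, taking Galois invariants identifies $\Pic X$ with $\Pic Y$.

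The cone $\Eff(W)$ is generated by finitely many nonzero effective classes $D_i$ \cite[Corollary 1.3.2]{BCHM}. Choose $j$ such that each $H^0(W,D_i)$ contains an irreducible representation of $G$ of dimension at most $2j+1$. The space $H^0(F,h)$ contains the trivial and adjoint representations. Multiplying highest weight vectors, we see that $H^0(F,jh)$ contains every irreducible representation of dimension at most $2j+1$. Therefore $h$ and all the $D_i+jh$ have invariant sections on $Y$, and so are effective on $X$.

Choose $\xi_0\in\Eff(W)^\vee$ with $\langle D_i,\xi_0\rangle\ge j$ for all $i$, and put $2C=-\langle K_W,\xi_0\rangle$. These choices are independent of $N$. By the previous paragraph,
\[ \Eff(X)^\vee\subset\{(\xi-d\xi_0,d)\mid\xi\in\Eff(W)^\vee,\ d\ge0\}. \]
The value of $-K_X$ at $(\xi-d\xi_0,d)$ is $-\langle K_W,\xi\rangle+2(N-C)d$. For $N>C$ this is positive away from the origin, so $-K_X$ is big. Integrating over the larger cone gives
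\[ \alpha(X)\le\frac{1}{(r-1)!}\cdot\frac{1}{2(N-C)}\int_{\Eff(W)^\vee}e^{\langle K_W,\xi\rangle}\,d\xi=\frac{N}{N-C}\,\alpha(Y). \qedhere \]
\end{proof}

We turn to counting. Say that $f\in F(\Q)$ is \emph{bad at $p$} if its reduction modulo $p$ lies in the closure of $F\setminus F^s$ in the Grassmannian over $\Z$.

\begin{lemma}\label{sieve} We have
\[ \lim_{p_0\to\infty}\limsup_{B\to\infty}\frac1B\,\#\{f\in F(\Q)\mid H(f)\le B,\ f\text{ is bad at some }p>p_0\}=0. \]
\end{lemma}

\begin{proof} Put $n=2N$. Points of $F(\Q)$ correspond to primitive rank two lattices in $\Z^n$, and we may take $H$ to be the $n$th power of the covolume. Write $B=R^n$. A lattice of covolume at most $R$ has a basis $v_1,v_2$ with
\[ |v_1|\le|v_2|,\qquad |v_1||v_2|\le2R,\qquad |\langle v_1,v_2\rangle|\le|v_1|^2/2. \]
Given $v_1$, the vector $v_2$ lies in a cylinder of height $|v_1|\ge1$ and radius $2R/|v_1|\ge1$, so there are $O(R^{n-1}|v_1|^{2-n})$ choices for it. Hence, for $\eta>0$, there are $O(\eta^2R^n)$ lattices with $|v_1|\le\eta\sqrt R$.

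For the remaining lattices, $(v_1,v_2)$ lies in a box in $\Z^{2n}$ of side $O(\sqrt R/\eta)$. If the lattice is bad at $p$, then this pair reduces modulo $p$ into a fixed closed subscheme of codimension at least $2$. By Ekedahl's sieve, in the form of \cite[Theorem 3.3]{Bh}, this happens at some $p>p_0$ for only $O_\eta(R^n/p_0+R^{n-1/2})$ pairs. Let $R\to\infty$, then $p_0\to\infty$, and then $\eta\to0$. \end{proof}

\begin{lemma}\label{product} Suppose Conjecture \ref{manin} holds for $W$, with thin set $\Theta_W$. Fix any adelic metric on $-K_Y$, and let $\nu_B$ be $B^{-1}(\log B)^{1-r}$ times the counting measure on the points of $(W(\Q)\setminus\Theta_W)\times F(\Q)$ of height at most $B$. Then:
\begin{enumerate}
\item The measures $\nu_B$ converge weakly to the restriction of $\alpha(Y)\beta(W)\tau_Y$ to $W(\Ad)^{\Br}\times F(\Ad)$.
\item The quantity $\limsup_{B\to\infty}\nu_B\{(w,f)\mid f\text{ is bad at some }p>p_0\}$ tends to $0$ as $p_0\to\infty$.
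\end{enumerate}
\end{lemma}

\begin{proof} A change of metric multiplies $H$ by a positive continuous function on $Y(\Ad)$ and divides $\tau_Y$ by the same function. A partition of unity shows that this affects neither statement. So we may use a product metric, for which $\tau_Y=\tau_W\times\tau_F$. It suffices to test (1) on products $\phi_1(w)\phi_2(f)$ of positive continuous functions.

Conjecture \ref{manin} holds for $F$ with empty thin set (\cite{FMT} and \cite[\S6]{Pe95}). Thus the sum of $\phi_2(f)$ over $H(f)\le t$ is $(c_2+o(1))t$, where $c_2=\alpha(F)\int\phi_2\,d\tau_F$. By hypothesis and partial summation,
\[ \sum_{\substack{w\in W(\Q)\setminus\Theta_W\\ H(w)\le B}}\frac{\phi_1(w)}{H(w)}\sim\frac{c_1}{r-1}(\log B)^{r-1},\qquad c_1=\alpha(W)\beta(W)\int\phi_1\,d\tau_W^{\Br}. \]
Now sum over $f$ first, with $t=B/H(w)$. The terms with $t$ below any fixed bound contribute $O(B(\log B)^{r-2})$. Hence $\int\phi_1\phi_2\,d\nu_B\to c_1c_2/(r-1)$. Since $\alpha(Y)=\alpha(W)\alpha(F)/(r-1)$, this is (1). The same summation, using Lemma \ref{sieve} for the sum over $f$, gives (2). \end{proof}

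\begin{proof}[Proof of Theorem \ref{main}] We may assume $\epsilon<1$. Take $X$ from Lemma \ref{X}, with $N$ so large that $C/N\le\epsilon/4$. Part (1) is Lemma \ref{nonthin} below. For part (2), assume Conjecture \ref{manin} for $W$, and fix a metric on $-K_X$ and a thin set $\Theta\subset X(\Q)$.

We begin by choosing $U$. Fix $w_0\in W(\Q)$, and let $\Omega_v\subset W(\Q_v)$ be the set of points at which every class in $\Br W$ takes the same value as at $w_0$. Then $\prod_v\Omega_v\subset W(\Ad)^{\Br}$. Since $W$ is rationally connected \cite{Zh}, the group $\Br W/\Br\Q$ is finite. So each $\Omega_v$ is open, and $\Omega_p=W(\Q_p)$ for almost all $p$. Each $\Omega_v$ is also $G(\Q_v)$-invariant. Indeed, as $W$ is proper, the pullback of a Brauer class along an orbit map is an unramified class on the rational variety $G_{\Q_v}$, and is therefore constant.

Choose a finite set of places $S$, containing $\infty$, such that the following hold away from $S$. The varieties $Y$ and $X$ have smooth projective models $\mathcal Y$ and $\mathcal X$, and $\mathcal X$ defines the metric on $-K_X$. The map $\pi$ extends to a principal $G$-bundle $\mathcal Y^s\to\mathcal X$, with $\mathcal Y^s$ open in $\mathcal Y$. A rational point $(w,f)$ lies in $\mathcal Y^s(\Z_p)$ unless $f$ is bad at $p$. Finally, $\Omega_p=W(\Q_p)$. By Lang's theorem and Hensel's lemma, for $p\notin S$ the map $\mathcal Y^s(\Z_p)\to\mathcal X(\Z_p)=X(\Q_p)$ is surjective, and its fibers are $G(\Z_p)$-orbits.

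By \cite[Theorem 3.5.3]{Se}, there is a finite set of primes $S'$, disjoint from $S$, such that $\Theta$ is not dense in $\prod_{p\in S'}X(\Q_p)$. Add these primes to $S$. Since $\pi$ is smooth, we can now choose small coordinate balls $U_v\subset X(\Q_v)$ for $v\in S$ such that
\[ U=\prod_{v\in S}U_v\times\prod_{p\notin S}X(\Q_p) \]
is disjoint from $\Theta$, and such that $\pi$ has an analytic section $s_v$ near $\overline{U_v}$ with values in $\Omega_v\times F(\Q_v)$. The boundary of $U$ has measure zero.

Next we lift $U$ to $Y(\Ad)$. Let $\omega$ generate the invariant top forms on $G$ over $\Z$. For the resulting Haar measures, $\mathcal K_p=G(\Z_p)$ has volume $1-p^{-2}$. The Tamagawa number of $G$ is $2$ \cite{We}, and $G(\Ad)=G(\Q)\cdot\bigl(G(\R)\times\prod_p\mathcal K_p\bigr)$, so $G(\Z)\backslash G(\R)$ has volume $2\zeta(2)$. Hence there is a relatively compact open set $\mathcal K_\infty\subset G(\R)$, whose left translates by $G(\Z)$ are pairwise disjoint, such that $\prod_v\vol(\mathcal K_v)\ge2-\epsilon/2$. Set
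\[ \mathcal D=\prod_{v\in S}\mathcal K_v\,s_v(U_v)\times\prod_{p\notin S}\mathcal Y^s(\Z_p). \]

The map $\pi$ is injective on $Y(\Q)\cap\mathcal D$. Indeed, two such points with the same image differ by a unique $\gamma\in G(\Q)$. The conditions at the primes give $\gamma\in G(\Z)$, and the condition at infinity then gives $\gamma=1$.

The form $\omega$ identifies $K_{\mathcal Y^s}$ with $\pi^*K_{\mathcal X}$. Give $-K_Y$ the metric of the model $\mathcal Y$ away from $S$. At $v\in S$, give it any metric that agrees with the one pulled back from $X$ on the compact set $\overline{\mathcal K_v}\,s_v(\overline{U_v})$. Then $\pi$ preserves the heights of the rational points of $\mathcal D$. On each factor of $\mathcal D$, the measure $\tau_{Y,v}$ is the product of $\tau_{X,v}$ with the Haar measure along the fibers. By Lemma \ref{X}(1), the convergence factors for $X$ and $Y$ are the same. Therefore
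\begin{equation}\label{two} \tau_Y(\mathcal D)=\tau_X(U)\prod_v\vol(\mathcal K_v)\ge(2-\epsilon/2)\,\tau_X(U). \end{equation}

For large $p_0$, let $\mathcal D(p_0)\supset\mathcal D$ be the set obtained by dropping the conditions at the primes $p>p_0$. It is open and is contained in $W(\Ad)^{\Br}\times F(\Ad)$. So Lemma \ref{product}(1) gives
\[ \liminf_{B\to\infty}\nu_B(\mathcal D(p_0))\ge\alpha(Y)\beta(W)\tau_Y(\mathcal D). \]
If $(w,f)$ is a rational point of $\mathcal D(p_0)\setminus\mathcal D$, then $f$ is bad at some $p>p_0$. Letting $p_0\to\infty$ and using Lemma \ref{product}(2), we get the same lower bound for $\liminf\nu_B(\mathcal D)$.

The points counted by $\nu_B(\mathcal D)$ map to distinct points of $X(\Q)\cap U$ of height at most $B$. By Lemma \ref{X}, the Picard rank of $X$ is $r$. By the same lemma and \eqref{two}, the lower limit in the theorem is at least
\[ \alpha(Y)\beta(W)\tau_Y(\mathcal D)\ge(1-\epsilon/4)(2-\epsilon/2)\,\alpha(X)\beta(X)\tau_X(U). \]
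Since $(1-\epsilon/4)(2-\epsilon/2)\ge2-\epsilon$, this proves (2). \end{proof}

\begin{lemma}\label{nonthin} The sets $W(\Q)$ and $X(\Q)$ are not thin. \end{lemma}

\begin{proof} Say that a variety has the Hilbert property if its set of rational points is not thin. This is a birational property, and rational varieties have it. Consider a dominant map with geometrically irreducible generic fiber. If the source has the Hilbert property, then so does the target, because preimages of thin sets are thin. If the target has it, and so do the fibers over all the rational points of a dense open set, then so does the source \cite[Theorem 1.1]{BFP}. It is therefore enough to treat $M$.

First consider the fiber of $z\mapsto[a]$ on $Z$ over a general point $[v]\in\PP^2(\Q)$, normalized by $a=v$. In the span of the five equations there is a pencil with $q(v,\cdot)=0$, and three further equations determine $c$. The pencil involves only $y$ and the class of $b$ modulo $v$, and it is general among pencils of forms $q(b,b)+q'(y,y)$ in these five variables. These include the diagonal pencils, so it defines a smooth quartic del Pezzo surface. The rational point of $Z_0$ gives a rational point on this surface, which thus has the Hilbert property \cite{St}. So does our fiber, which is birational to the product of the surface with $\mathbb A^2$. By symmetry, the same holds for the fibers of $z\mapsto[c]$.

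Let $E\subset Z\times Z$ be the hypersurface $m(a,c')=0$. It is geometrically irreducible by Bertini's theorem, since $m$ is general and the loci $a=0$ and $c=0$ have codimension $3$ in $Z$. It fibers over a rational hypersurface in $\PP^2\times\PP^2$, with general fiber a product of two of the fibers just considered. So $E$ has the Hilbert property.

For $(z,z')\in Z\times Z$, put
\[ Q_{z,z'}=\{g\in\PP^3\mid\Phi(z,g\cdot z')=0\},\qquad C_{z,z'}=Q_{z,z'}\cap\{\det g=0\}. \]
At a general point of $Z$ the $u_j$ span $\mathfrak{sl}_2$ and $y\ne0$. For two such points, varying $\Phi$ produces every quadratic form in $g$, because these forms are spanned by $\det g$ and the matrix coefficients of $u\mapsto gu\adj(g)$. As $\Phi$ is general, $Q_{z,z'}$ is therefore a smooth quadric, and $C_{z,z'}$ a smooth connected curve, over a dense $G\times G$-invariant open subset of $Z\times Z$. We work over this open set, and define
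\begin{align*}
I&=\{(z,z',g)\mid g\in C_{z,z'}\},\\
J&=\{(z,z',g')\mid g'\in Q_{z,z'}\}.
\end{align*}

The variety $I$ maps $G\times G$-equivariantly to the flag variety $\{\det g=0\}=\PP^1\times\PP^1$. For $g=\operatorname{diag}(0,1)$ we have $\Phi(z,g\cdot z')=m(a,c')$, so the fiber there is open in $E$. Thus $I$ is birational to $E\times\PP^1\times\PP^1$ and has the Hilbert property. The projection $I\times_{Z\times Z}J\to I$ is a smooth quadric bundle with the section $g'=g$, so $I\times_{Z\times Z}J$ has the Hilbert property as well. Its projection to $J$ has the geometrically irreducible fibers $C_{z,z'}$, so $J$ has the Hilbert property. Finally, $(z,z',g')\mapsto(z,g'\cdot z',g')$ is a birational map from $J$ to $M\times G$. \end{proof}

\begin{thebibliography}{99}

\bibitem{BFP} L. Bary-Soroker, A. Fehm and S. Petersen, \emph{On varieties of Hilbert type}, Ann. Inst. Fourier \textbf{64} (2014).

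\bibitem{BT96} V. Batyrev and Y. Tschinkel, \emph{Rational points on some Fano cubic bundles}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{323} (1996).

\bibitem{BT98} V. Batyrev and Y. Tschinkel, \emph{Tamagawa numbers of polarized algebraic varieties}, Ast\'erisque \textbf{251} (1998).

\bibitem{Bh} M. Bhargava, \emph{The geometric sieve and the density of squarefree values of invariant polynomials}, arXiv:1402.0031.

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem{FMT} J. Franke, Y. Manin and Y. Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. \textbf{95} (1989).

\bibitem{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem{LST} B. Lehmann, A. K. Sengupta and S. Tanimoto, \emph{Geometric consistency of Manin's conjecture}, Compos. Math. \textbf{158} (2022).

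\bibitem{LT} B. Lehmann and S. Tanimoto, \emph{A counterexample to Manin's Conjecture for almost Fano varieties}, arXiv:2611.08890.

\bibitem{LZZ} X. Lin, N. Zhang and S. Zhang, \emph{Stably irrational varieties with full exceptional collections}, arXiv:2612.20802.

\bibitem{LS24} D. Loughran and T. Santens, \emph{Malle's conjecture and Brauer groups of stacks}, preprint, 2024.

\bibitem{LS26} D. Loughran and T. Santens, \emph{The leading constant in Malle's conjecture}, arXiv:2606.04983.

\bibitem{MFK} D. Mumford, J. Fogarty and F. Kirwan, \emph{Geometric invariant theory}, third edition, Springer, 1994.

\bibitem{OR} J. C. Ottem and J. V. Rennemo, \emph{Fano varieties with torsion in the third cohomology group}, with an appendix by J. Koll\'ar, arXiv:2309.10793.

\bibitem{Pe95} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. \textbf{79} (1995).

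\bibitem{Pe03} E. Peyre, \emph{Points de hauteur born\'ee, topologie ad\'elique et mesures de Tamagawa}, J. Th\'eor. Nombres Bordeaux \textbf{15} (2003).

\bibitem{Sal} P. Salberger, \emph{Tamagawa measures on universal torsors and points of bounded height on Fano varieties}, Ast\'erisque \textbf{251} (1998).

\bibitem{Se} J.-P. Serre, \emph{Topics in Galois theory}, second edition, A K Peters, 2008.

\bibitem{St} S. Streeter, \emph{Hilbert property for double conic bundles and del Pezzo varieties}, arXiv:1812.05937.

\bibitem{We} A. Weil, \emph{Adeles and algebraic groups}, Birkh\"auser, 1982.

\bibitem{Zh} Q. Zhang, \emph{Rational connectedness of log $\Q$-Fano varieties}, J. Reine Angew. Math. \textbf{590} (2006).

\end{thebibliography}

\end{document}
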